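# The Brunet–Derrida–Mueller–Munier speed formula for colliding populations, branching–selection systems and the noisy FKPP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunet, Derrida, Mueller and Munier conjectured in 2006 that a pulled front made of $N$ particles moves at speed $v-\chi/(\log N+3\log\log N)^2$, up to smaller terms. We prove this with error $O(\log^{-3}N)$. The result covers the $N$-particle branching random walk and branching Brownian motion, the FKPP equation with Wright–Fisher noise, the original Brunet–Derrida model, products of sparse nonnegative random matrices, and Kac-type collision systems. As an application, we determine the almost sure growth rate of the finite population behind the Bassetti–Toscani kinetic model of duplication, loss and copy. In particular, we find exactly when the mean-field growth rate is correct.

## 1. Introduction

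### 1.1 The question

Bassetti and Toscani [2] consider $N$ agents holding integers $V_1,\dots,V_N\ge0$. When agents $i$ and $j$ collide, their values become

$$V_i'=\sum_{k\le V_i}\alpha_k+\sum_{k\le V_j}\beta_k,\qquad V_j'=\sum_{k\le V_j}\alpha'_k+\sum_{k\le V_i}\beta'_k. \tag{1}$$

The summands are independent copies of nonnegative integer variables $\alpha,\beta$ with means $a,b>0$. We let each pair collide at rate $1/(N-1)$.

The paper [2] studies the Boltzmann equation describing $N=\infty$. When $a+b>1$, its mean grows like $e^{(a+b-1)t}$. The solution rescaled by its mean is shown to converge under a condition equivalent to $a\log a+b\log b<a+b-1$.

We ask how fast the finite population grows. When this inequality is reversed, the values $\log V_i$ form a pulled front. The question then becomes an instance of the conjecture in [9].

### 1.2 Results

A *configuration* $X$ is a finite point measure on $\mathbb R$. We write $|X|$ for its number of points, $\max X$ for its rightmost point, $\langle X,f\rangle=\sum_{x\in X}f(x)$, and $e_s(x)=e^{sx}$.

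Each model below has an underlying branching random walk. In one time unit, a particle at $x$ is replaced by an independent copy of a point process $\Xi$ shifted by $x$. Put $\Lambda(s)=\log \mathbb E\langle\Xi,e_s\rangle$.

**Assumption (A).**

- $|\Xi|\ge1$ almost surely, $\mathbb E|\Xi|>1$, and $\mathbb E|\Xi|^2<\infty$.
- There is $\theta>0$ such that $\Lambda$ is finite on an open interval containing $[0,\theta]$ and $\theta\Lambda'(\theta)=\Lambda(\theta)$.
- $\mathbb E\langle\Xi,e_r\rangle^2<\infty$ for some $r\in(\theta/2,\theta)$.

These conditions force $\Lambda''(\theta)>0$. The last one follows from the second for bounded offspring numbers and for binary branching in continuous time. Set

$$v=\Lambda'(\theta),\qquad \chi=\frac{\pi^2}{2}\,\theta\Lambda''(\theta),\qquad L=\log N+3\log\log N .$$

We consider five models.

**(a) The $N$-branching random walk.** After each branching step, keep the $N$ rightmost particles.

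**(b) The $N$-branching Brownian motion.** Standard Brownian particles split in two at rate 1, and only the $N$ rightmost are kept. Here $\Lambda(s)=1+s^2/2$.

**(c) Collision systems.** Each pair of agents collides at rate $1/(N-1)$, and
$$(V_i,V_j)\mapsto(AV_i+B'V_j,\;BV_i+A'V_j).$$
The positive weights are drawn afresh at each collision, and the pairs $(A,B)$, $(A',B')$ are exchangeable. Positions are $\log V_i$, and $\Lambda(s)=\mathbb E[A^s+B^s]-1$.

**(d) Sparse random matrices.** Let $V_i(n+1)=\sum_{k=1}^dA_{ik}V_{J_{ik}}(n)$ with $d\ge2$. The weights $A_{ik}>0$ are i.i.d. and the indices $J_{ik}$ are uniform on $\{1,\dots,N\}$. All are independent and drawn afresh at each step. Positions are $\log V_i$, and $\Lambda(s)=\log(d\,\mathbb EA^s)$. Such products were studied by Cook and Derrida [11].

In (c) and (d) we assume $\theta<1$. We also allow the *max versions*, with sums replaced by maxima, for any $\theta$. These include the clock model of van Zon, van Beijeren and Dellago [18] and the original model of Brunet and Derrida [8].

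In (a)–(d), start with $N$ particles at the origin. The speed $v_N=\lim_t\max X_t/t$ exists almost surely and is deterministic, by the subadditive ergodic theorem.

**(e) The noisy FKPP equation.** Let
$$\partial_tu=\partial_x^2u+u(1-u)+\sqrt{u(1-u)/N}\;\dot W .$$
The initial datum is continuous and $[0,1]$-valued, equal to 1 on $(-\infty,-x_0]$ and to 0 on $[x_0,\infty)$. For large $N$, the speed $v_N=\lim_t t^{-1}\sup\{x:u(t,x)>0\}$ exists and is deterministic [15]. Here $\Lambda(s)=1+s^2$, $v=2$ and $\chi=\pi^2$.

**Theorem 1.** *Under (A), in each of the models (a)–(e),*

$$v_N=v-\frac{\chi}{L^2}+O\Big(\frac1{L^3}\Big)=v-\frac{\chi}{\log^2N}+\frac{6\chi\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big). \tag{2}$$

Replacing $N$ by $2N$ changes $\chi/L^2$ by order $L^{-3}$. So (2) is as precise as a formula can be without fixing the normalization of $N$.

**Theorem 2.** *In the system (1), suppose $a+b>1$ and $\alpha,\beta$ have finite variances. Let $v_N$ be the speed of model (c) with $A=A'=a$ and $B=B'=b$. For large $N$ and any nonzero initial state, the population survives with positive probability, and*
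$$\frac1t\log\sum_iV_i(t)\to v_N\quad\text{almost surely on survival.}$$

1. *If $a\log a+b\log b\le a+b-1$, then $v_N\to a+b-1$.*
2. *Otherwise, (2) holds with $\Lambda(s)=a^s+b^s-1$, and $0<v<a+b-1$.*

For example, the mutation model of [2] with $a=2$ and $b\le 1/10$ falls in the second case.

### 1.3 Previous results

Brunet and Derrida [8] predicted the term $\chi/\log^2N$. Brunet, Derrida, Mueller and Munier [9] predicted the next term. The best rigorous results I know are the following.

- For (a) with binary branching, Bérard and Gouéré [3] proved $v-v_N\sim\chi/\log^2N$. Their hypotheses imply (A).
- For (e), and for more general equations, Mueller, Mytnik and Quastel [14] obtained the first correction with error $O(\log\log N/\log^3N)$. Their bounds place the coefficient of this error between a negative constant and $8\pi^2$. Theorem 1 gives the conjectured value $6\pi^2$.
- For (b), Maillard [13] proved convergence of the recentred position to a Lévy process on the time scale $\log^3N$, from a specially prepared initial state. His centring uses $L$. He notes that his theorem leaves open a different speed on longer time scales.
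- For (c) and (d), I know of no earlier proof even of the first correction. The $N=\infty$ equation for linear collisions, at and beyond the boundary of the regime in [2], is analysed in [7, 10].

The predictions on long-time fluctuations and genealogy that accompany (2) in the physics literature are not addressed here.

### 1.4 Method

The upper bound comes from a Lyapunov function that adds the running maximum to a weighted particle count. It shows that a strip of width $\ell$ bounds the speed by $v-\chi/\ell^2+O(\ell^{-3}+Ne^{-\ell})$. The two errors balance at $\ell=L$.

For the lower bound, we keep only the particles in a strip. Over time $\ell^3$, selection destroys a fraction of order $e^\ell/(N\ell^3)$ of their weight. This also gives $\ell=L$. A restart argument with bounded expected cost then extends the estimate to all times.

Sine-weighted counts in a strip and their second moments come from Berestycki, Berestycki and Schweinsberg [4] and Maillard [13]. Monotone comparison and restarting are used in [3, 14].

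## 2. Two general criteria

Assume (A), and let $Pf(x)=\mathbb E\langle\Xi,f(x+\cdot)\rangle$. Let $(X_n)$ be a translation-invariant Markov chain on configurations, with deterministic nonempty $X_0$. Write $X'$ for the state one step after $X$.

The upper bound needs one hypothesis.

**(U)** There are $p>\theta$ and $C_*$ with the following property. Let $f>0$ be nondecreasing, with $f/e_p$ nonincreasing, $f/e_\theta$ bounded, and $f/e_\theta$ constant on $(-\infty,z]$. Then, for every state $X$,
$$\mathbb E\langle X',f\rangle\le\langle X,P(f1_{[z,\infty)})\rangle+C_*Nf(z).$$

**Theorem 3.** *Under (U), for large $N$,*
$$\limsup_{n\to\infty}\frac1n\,\mathbb E\big(\max X_n-n(v-\chi/L^2)\big)^+\le C/L^3.$$

For the lower bound, assume that the state space is closed under deleting particles and that the empty state is absorbing.

**(L1)** From any nonempty $X$, the state $X'$ can be coupled with one free branching step $\widetilde X$ so that $\emptyset\ne X'\subset\widetilde X$ and
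$$\mathbb E\langle\widetilde X-X',e_{2s}\rangle\le\frac{C_*}N\langle X,e_s\rangle^2\qquad\text{for }s\in\{0,r\}.$$

**(L2)** There is a partial order $\preceq$ such that $Y\subset X$ implies $Y\preceq X$, and $Y\preceq X$ implies $\max Y\le\max X$. If $Y\preceq X$, the next states can be coupled so that $Y'\preceq X'$.

Thus, under (L2), deleting particles at any times gives a lower bound for the maximum.

**Theorem 4.** *Under (L1) and (L2), for large $N$, almost surely*
$$\liminf_{n\to\infty}\frac{\max X_n}n\ge v-\frac{\chi}{L^2}-\frac{C}{L^3}.$$

In both theorems, $C$ and the threshold for $N$ depend only on the law of $\Xi$ and on $p,r,C_*$. Constants $c,C>0$ may change from line to line.

**Normalization.** Replace a position $x$ at time $n$ by $\theta x-n\Lambda(\theta)$. This preserves the form of the hypotheses. In Sections 3–5 we may therefore assume
$$\theta=1,\qquad\Lambda(1)=\Lambda'(1)=0,\qquad p>1,\qquad \tfrac12<r<1.$$
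Put $\sigma^2=\Lambda''(1)$ and $\lambda(\ell)=\pi^2\sigma^2/(2\ell^2)$. The target speed is now $-\lambda(L)$.

Define $\xi$ by $\mathbb E\phi(\xi)=\mathbb E\langle\Xi,e_1\phi\rangle$. It has mean 0, variance $\sigma^2$, and exponential moments near 0. For $\gamma\ge0$, put $\eta=\xi+\gamma$ and $P_\gamma f(y)=Pf(y+\gamma)$. Then

$$P_\gamma(e_1\phi)(y)=e^{y+\gamma}\,\mathbb E\phi(y+\eta). \tag{3}$$

## 3. Test functions

Let $I=[-\ell,0]$, and put $\rho(y)=1+\min(|y|,y+\ell)$ for $y\in I$.

**Lemma 5.** *Fix $p>1$. For all large $\ell$ there are $w_\pm:\mathbb R\to[0,\infty)$ with the following properties, uniformly in $\gamma\in[0,\lambda(\ell)]$.*

*(i) On $I$, $c\rho e_1\le w_+\le C\rho e_1$ and $w_-\le Cw_+$. Also $w_-\ge c$ on $[-2,-1]$, and $w_-=0$ outside $I$.*

*(ii) $w_+=0$ on $(-\infty,-\ell)$, and $0\le(\log w_+)'\le p$ on $I$. For $y\ge0$, $w_+(y)=w_+(0)+y$, where $w_+(0)\ge1$.*

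*(iii) On $I$,*
$$P_\gamma w_+\le e^{\gamma-\lambda(\ell)+C\ell^{-3}}w_+-c\rho^{-3}e_1,\qquad P_\gamma w_-\ge e^{\gamma-\lambda(\ell)-C\ell^{-3}}w_- .$$

*(iv) For $y<-\ell$, $P_\gamma w_+(y)\le w_+(-\ell)e^{y+\ell}$.*

*Proof.* We choose a large constant $H$ first, and then take $\ell$ large. Constants $C_0$ do not depend on $H$. Define
$$\omega=\frac{\pi}{\ell+2H},\qquad h(y)=\frac{\sin(\omega(H-y))}{\omega},\qquad q=\frac1h+H\omega^2h^2,$$
$$\phi_+=h-q,\qquad\phi_-=h+q-m,\qquad m=h(0)+q(0).$$
We may assume $H\omega\le1/8$, $m\le H+1$ and $\gamma\le C_0\omega^2$. On $I$,
$$\tfrac2\pi(H+\rho-1)\le h\le H+\rho-1.$$

The identities $h''=-\omega^2h$ and $h'^2=1-\omega^2h^2$ give

$$q''+\omega^2q=2h^{-3}+2H\omega^2-3H\omega^4h^2. \tag{4}$$

Let $J=\{y\in(-\ell-H,H):h(y)\ge H/\pi\}$, an interval containing $I$. The same identities and $\omega h\le1$ give, on $J$,
$$h/2\le\phi_+\le h,\quad|\phi_-|\le C_0h,\quad|\phi_\pm'|\le2,\quad|\phi_\pm''|\le C_0,\quad|\phi_\pm'''|\le C_0(\omega^2+h^{-4}).$$

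Set $w_\pm=e_1\phi_\pm$ on $I$, and extend as prescribed in (i) and (ii). On $J$, the function $\phi_-$ is an increasing function of $h$, with derivative at least $3/4$, and it vanishes at both ends of $I$. This and the bounds above give (i). They give (ii) because $|\phi_+'|/\phi_+\le 2\pi/H$ on $I$.

Put $\bar\phi_\pm=w_\pm/e_1$. On $J$ we have $\bar\phi_-\ge\phi_-$, since $\phi_-\le0$ on $J\setminus I$. We also have $\bar\phi_+\le\phi_+$ on $J$, since $\phi_+>0$ there and $(e_1\phi_+)'\ge1$ on $J\cap[0,\infty)$.

Fix $y\in I$ and let $G=\{|\eta|\le h(y)/2\}$. On $G$, the segment from $y$ to $y+\eta$ lies in $J$, and $h\ge h(y)/2$ along it. Moreover,
$$\mathbb E[h(y)+|\eta|+\eta^2;G^c]\le C_0h(y)^{-4}.$$
We have $\mathbb E\eta=O(\omega^2)$ and $\mathbb E\eta^2=\sigma^2+O(\omega^2)$. Taylor's formula therefore gives
$$\Big|\mathbb E[\phi_\pm(y+\eta);G]-\phi_\pm(y)-\tfrac{\sigma^2}2\phi_\pm''(y)\Big|\le C_0(\omega^2+h(y)^{-4}).$$

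On $G^c$, use $\bar\phi_-\ge0$ and $\bar\phi_+(y+\eta)\le h(y)+|\eta|$. With (4), and with the right sides evaluated at $y$, we obtain
$$\mathbb E\bar\phi_+(y+\eta)\le\big(1-\tfrac{\sigma^2\omega^2}2\big)\phi_+-\sigma^2\big(h^{-3}+H\omega^2-\tfrac32H\omega^3h\big)+C_0(\omega^2+h^{-4}),$$
$$\mathbb E\bar\phi_-(y+\eta)\ge\big(1-\tfrac{\sigma^2\omega^2}2\big)\phi_-+\sigma^2\big(h^{-3}+\tfrac{H-1}2\omega^2-\tfrac32H\omega^3h\big)-C_0(\omega^2+h^{-4}).$$
In the term $H\omega^3h$, use $h\le2\phi_+$ for the first line and $h\le\phi_-+m$ for the second. Note that $\frac32H\omega^3m\le\frac3{16}(H+1)\omega^2$. For large $H$ the errors with $C_0$ are absorbed, so
$$\mathbb E\bar\phi_+(y+\eta)\le\big(1-\tfrac{\sigma^2\omega^2}2+C\omega^3\big)\phi_+-\tfrac{\sigma^2}2h^{-3},\qquad \mathbb E\bar\phi_-(y+\eta)\ge\big(1-\tfrac{\sigma^2\omega^2}2-C\omega^3\big)\phi_- .$$
Since $\sigma^2\omega^2/2=\lambda(\ell)+O(\ell^{-3})$, (iii) follows from (3).

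Finally, $\bar\phi_+(z)\le\phi_+(-\ell)+2(z+\ell)$ for $z\ge-\ell$. Hence, for $y<-\ell$,
$$e^\gamma\,\mathbb E\bar\phi_+(y+\eta)\le e^\gamma\big(\phi_+(-\ell)\,\mathbb P(\eta>0)+2\mathbb E|\eta|\big).$$
For small $\gamma$, the probability $\mathbb P(\eta>0)$ is bounded away from 1. Since $\phi_+(-\ell)\ge H/\pi$, the right side is at most $\phi_+(-\ell)$ for large $H$. This proves (iv). ∎

## 4. The upper bound

*Proof of Theorem 3.* Take $\ell=L$ and $\gamma=\lambda(L)-CL^{-3}$, with $C$ as in Lemma 5(iii). Let $f=w_+$ on $[-L,\infty)$, and $f(y)=w_+(-L)e^{y+L}$ for $y<-L$. By Lemma 5, $f$ is admissible in (U) with $z=-L$, and

$$P_\gamma w_+\le f\ \text{ on }(-\infty,0],\qquad Nf(-L)\le CNe^{-L}\le CL^{-3}. \tag{5}$$

Let $\widehat X_n$ be $X_n$ shifted by $\gamma n$. Define
$$M_n=\max_{j\le n}\max\widehat X_j,\qquad F_n=M_n+\langle\widehat X_n,f(\cdot-M_n)\rangle .$$
We claim that

$$F_{n+1}\le M_n+\langle\widehat X_{n+1},f(\cdot-M_n)\rangle. \tag{6}$$

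If $M_{n+1}=M_n$, this is an equality. Otherwise, let $z=M_{n+1}-M_n>0$. A rightmost particle contributes $f(0)$ to the left side and $f(z)=f(0)+z$ to the right side. The difference pays for the increase of the maximum. Every other particle contributes at least as much to the right side as to the left, because $f$ is nondecreasing. This proves (6).

All particles of $\widehat X_n$ lie at or below $M_n$. So (6), (U) and (5) give
$$\mathbb E[F_{n+1}\mid X_0,\dots,X_n]\le M_n+\langle\widehat X_n,P_\gamma w_+(\cdot-M_n)\rangle+CL^{-3}\le F_n+CL^{-3}.$$
Thus $\mathbb EM_n\le F_0+CnL^{-3}$. The theorem follows because $M_n\ge M_0$ and $\max X_n+\lambda(L)n\le M_n+CnL^{-3}$. ∎

## 5. The lower bound

In this section $\gamma=\lambda(\ell)$, and we use Lemma 5 with $p=2$. Put
$$Qf=1_IP_\gamma(1_If),\qquad\|f\|=\sup_I\frac{|f|}{e_r},\qquad g=1_Ie_r .$$
With $\kappa=e^{C\ell^{-3}}$, the following hold on $I$:

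$$Q^nw_+\le\kappa^nw_+,\qquad Q^nw_-\ge\kappa^{-n}w_-,\qquad\sum_{j<n}Q^j(1_Ie_{2r})\le C\kappa^nw_+ . \tag{7}$$

The first two are Lemma 5(iii) iterated. For the third, $2r>1$ gives $e_{2r}\le C\rho^{-3}e_1\le C(\kappa w_+-Qw_+)$ on $I$. Apply $\kappa^{-j-1}Q^j$ and sum the telescoping series.

Lemma 5(i) also gives

$$\|w_\pm\|\le C,\qquad w_+\le Ce^{(2r-1)\ell}e_{2r}\ \text{ on }I. \tag{8}$$

### 5.1 Mass near the bottom of the strip

**Lemma 6.** *For all large $\ell$ and all integers $t\ge0$,*
$$\sum_{n=0}^t\|Q^ng\|^2\le Ce^{Ct/\ell^3}\,\ell^{-3}e^{2(1-r)\ell}.$$

*Proof.* Let $S_n$ be a random walk from 0 with steps distributed as $\eta$. Let $\Omega_n(y)$ be the event that $y+S_i\in I$ for all $i\le n$. By (3),

$$Q^ng(y)=e^{\gamma n+ry}\,\mathbb E\big[e^{-(1-r)S_n};\Omega_n(y)\big]. \tag{9}$$

Put $n_0=\lceil\ell^2\rceil$, so that $\gamma n_0\le C$.

*Case $n\le\ell^{3/2}$.* We have $S_n\ge-\ell$ on $\Omega_n(y)$. Chernoff's bound gives $\mathbb P(S_n\le-\ell/2)\le e^{-c\sqrt\ell}$. Hence $\|Q^ng\|\le Ce^{(1-r)\ell-c\sqrt\ell}$.

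*Case $\ell^{3/2}<n\le n_0$.* We use two classical estimates for a centred walk with finite positive variance [12, 16]:
$$\mathbb P\big(\min_{i\le n}S_i\ge-x\big)\le\frac{C(1+x)}{\sqrt n}\quad(x\ge0),\qquad\sup_x\mathbb P(S_n\in[x,x+1])\le\frac C{\sqrt n}.$$
They apply to our $S$ and to $-S$ up to time $n_0$, since the accumulated drift is bounded.

For an integer $j\ge0$, consider the event $\Omega_n(y)\cap\{y+S_n+\ell\in[j,j+1]\}$. Split the increments into three nearly equal blocks.

- In the first block, the walk does not cross the end of $I$ nearest to $y$. This has probability at most $C\rho(y)/\sqrt n$.
- In the last block, the reversed walk $S_{n-i}-S_n$ stays at or above $-j-1$. This has probability at most $C(1+j)/\sqrt n$.
- Given these two blocks, the middle sum must lie in a prescribed unit interval. This has probability at most $C/\sqrt n$.

So the event has probability at most $C\rho(y)(1+j)n^{-3/2}$. Summing over $j$ in (9) gives
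$$Q^ng\le Ce^{(1-r)\ell}n^{-3/2}w_+ .$$

*Case $n>n_0$.* The bound at $n_0$ and (7) give $Q^ng\le C\kappa^ne^{(1-r)\ell}\ell^{-3}w_+$.

Now use $\|w_+\|\le C$, square, and sum over the three ranges. The total is at most
$$Ce^{2(1-r)\ell}\big(\ell^{3/2}e^{-c\sqrt\ell}+\ell^{-3}+t\ell^{-6}\kappa^{2t}\big).\qquad∎$$

### 5.2 Returning to the top of the strip

Put $T=\lceil L^3\rceil$ and $k_*=\lfloor(\log L)^2\rfloor$.

**Lemma 7.** *There are constants $R,C_R$ such that the following holds for large $N$. Let $1\le k\le k_*$ and $T\le t\le(k+1)T$ be integers. Suppose $X_0$ has at least $K=\lceil e^{Rk}\rceil$ particles in $[-2,-1]$. Then, with probability at least $1-2e^{-k}$,*
$$\max X_n+\lambda(L)n\ge-C_Rk^2\quad\text{for some }n\in(t-T,t].$$

*Proof.* Let $R\ge1$, $\ell=L-2Rk$ and $\ell'=L-4Rk$. Take $N$ large enough, depending on $R$, that $\ell'\ge L/2$. Constants $C$ in this proof do not depend on $R$ or $k$. In particular, $\kappa^t\le e^{Ck}$.

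Let $Y_0$ consist of $K$ of the initial particles in $[-2,-1]$. To obtain $Y_{n+1}$ from $Y_n$, run one step of the chain, shift by $\gamma$, and delete the particles outside $I$. By (L2), we may couple so that $\max X_n+\gamma n\ge\max Y_n$ for all $n$.

*Step 1: decomposition.* Realize the steps of $Y$ as in (L1). Let $\widetilde Y_j$ be the shifted free offspring of $Y_{j-1}$. Let $D_j\subset\widetilde Y_j$ be the particles removed by the chain. For $f\ge0$ supported in $I$, put
$$\Delta_j(f)=\langle\widetilde Y_j,f\rangle-\langle Y_{j-1},Qf\rangle .$$
Telescoping gives

$$\langle Y_n,f\rangle=\langle Y_0,Q^nf\rangle+\sum_{j=1}^n\Delta_j(Q^{n-j}f)-\sum_{j=1}^n\langle D_j,Q^{n-j}f\rangle . \tag{10}$$

The $\Delta_j$ are martingale differences. Put $b_j=\mathbb E\langle Y_j,e_{2r}\rangle$. Independence of the families and $\mathbb E\langle\Xi,e_r\rangle^2<\infty$ give the first bound below. Taking expectations in (10) and using (7) gives the second:

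$$\mathbb E\Delta_j(f)^2\le C\|f\|^2b_{j-1},\qquad\sum_{j<t}b_j\le e^{Ck}K. \tag{11}$$

*Step 2: the loss due to selection.* Take $f=g$ in (10) and drop the last sum. Since $\langle Y_n,g\rangle\ge0$, we may square the resulting inequality to get
$$\mathbb E\langle Y_n,e_r\rangle^2\le K^2\|Q^ng\|^2+C\sum_{j=1}^nb_{j-1}\|Q^{n-j}g\|^2 .$$
Lemma 6 and (11) then give
$$\sum_{n<t}\mathbb E\langle Y_n,e_r\rangle^2\le e^{Ck}K^2\ell^{-3}e^{2(1-r)\ell}.$$
By (7) and (8), $Q^{t-j}w_-\le e^{Ck}e^{(2r-1)\ell}e_{2r}$. So (L1) yields

$$\mathbb E\sum_{j=1}^t\langle D_j,Q^{t-j}w_-\rangle\le e^{Ck}K^2\frac{e^\ell}{N\ell^3}\le e^{Ck}K^2e^{-2Rk}. \tag{12}$$

The last inequality uses $e^L=N\log^3N$.

*Step 3: the weight persists.* Take $f=w_-$ and $n=t$ in (10). By (7), the first term satisfies
$$m_0:=\langle Y_0,Q^tw_-\rangle\ge e^{-Ck}K.$$
By (7), (8) and (11), the martingale term has variance at most $e^{Ck}K$. Chebyshev's inequality, Markov's inequality and (12) give

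$$\mathbb P\big(\langle Y_t,w_-\rangle<m_0/3\big)\le e^{Ck}\big(K^{-1}+Ke^{-2Rk}\big)\le e^{(C-R)k}. \tag{13}$$

*Step 4: persistence forces a visit near the top.* Let $I'=[-\ell,-2Rk]$, which has length $\ell'$. Let $E$ be the event that $Y_n$ is supported in $I'$ for every $n\in(t-T,t]$. Put $Q'f=1_{I'}P_\gamma(1_{I'}f)$.

Let $w^\circ(y)=e^{-2Rk}w_+^{(\ell')}(y+2Rk)$, where $w_+^{(\ell')}$ is the function from Lemma 5 for length $\ell'$. Since $\gamma\le\lambda(\ell')$, that lemma gives, on $I'$,
$$w_-\le C(1+2Rk)w^\circ,\qquad w^\circ\le Cw_+,\qquad Q'w^\circ\le e^{\lambda(\ell)-\lambda(\ell')+C\ell^{-3}}w^\circ .$$
We have $\lambda(\ell')-\lambda(\ell)\ge2\pi^2\sigma^2Rk/\ell^3$ and $T-1\ge\ell^3$. Therefore
$$\mathbb E[\langle Y_t,w_-\rangle;E]\le\big\langle Y_0,Q^{t-T+1}(Q')^{T-1}w_-\big\rangle\le(1+2Rk)\,e^{Ck-2\pi^2\sigma^2Rk}K.$$
By Markov's inequality and (13),
$$\mathbb P(E)\le e^{(C-R)k}+(1+2Rk)\,e^{Ck-2\pi^2\sigma^2Rk}.$$
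For a large fixed $R$, this is at most $2e^{-k}$ for all $k\ge1$.

On $E^c$, some $n\in(t-T,t]$ satisfies $\max X_n+\lambda(\ell)n\ge-2Rk$. Since $(\lambda(\ell)-\lambda(L))t\le CRk^2$, the lemma follows. ∎

### 5.3 Restarting at bounded expected cost

*Proof of Theorem 4.* By (L2) and translation invariance, we may start from one particle at 0. Let $\mathcal B_n$ be the free branching random walk, coupled by (L1) so that $\emptyset\ne X_n\subset\mathcal B_n$.

*Step 1: producing $K$ particles.* By (L1) with $s=0$, the probability of any removal in the first $j$ steps is at most
$$C_*N^{-1}\sum_{i<j}\mathbb E|\mathcal B_i|^2\le C^j/N.$$
Convexity of $x\mapsto1/x$ gives $\mathbb E|\mathcal B_j|^{-1}\le(\mathbb E|\Xi|^{-1})^j$, and $\mathbb E|\Xi|^{-1}<1$. Hence $\mathbb P(|\mathcal B_j|\le e^{cj})\le e^{-cj}$. Since $\Lambda$ is finite near 0, all of $\mathcal B_j$ lies in $[-Cj,Cj]$ with probability at least $1-e^{-j}$.

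Take $j=R'k$, where $R'$ is a large fixed integer and $1\le k\le k_*$. Then $j=o(\log N)$. By the pigeonhole principle, with probability at least $1-3e^{-k}$, some unit interval within distance $Ck$ of 0 contains at least $\lceil e^{Rk}\rceil$ particles of $X_j$.

Apply Lemma 7 from time $j$, after a translation, with $t=(k+1)T-j$. For a suitable constant $C_1$, the events
$$\mathcal A_k=\big\{\max X_n+\lambda(L)n\ge-C_1k^2\text{ for some }n\in(kT,(k+1)T]\big\}$$
therefore satisfy

$$\mathbb P(\mathcal A_k^c)\le5e^{-k},\qquad1\le k\le k_*. \tag{14}$$

*Step 2: one cycle.* Let $\tau$ be the first time $n$ that witnesses one of $\mathcal A_1,\dots,\mathcal A_{k_*}$. If there is none, let $\tau=n_*:=(k_*+1)T$. This is a stopping time with $T<\tau\le n_*$. Put $\Gamma=\max X_\tau+\lambda(L)\tau$.

For a small $\delta>0$ we have $\mathbb P(\max X_n\le-x)\le e^{-\delta x+n\Lambda(-\delta)}$. So the negative part satisfies $\|(\max X_n)^-\|_{L^2}\le Cn$. By (14) and Cauchy–Schwarz,
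$$\mathbb E\,\Gamma^-\le C_1+\sum_{k=2}^{k_*}C_1k^2\,\mathbb P(\mathcal A_{k-1}^c)+Cn_*e^{-k_*/2}\le C,$$
uniformly in $N$.

*Step 3: iteration.* At time $\tau$, delete everything except one rightmost particle, and repeat. By (L2), this gives a lower bound for $\max X_n$ at all times.

Up to translation, the cycles are i.i.d., and at most $n/T$ of them finish by time $n$. By the law of large numbers, their gains $\Gamma$ sum to at least $-(C+o(1))n/T$. The unfinished cycle costs $o(n)$ almost surely, because the largest losses within cycles are i.i.d. and integrable. Hence
$$\liminf_n\frac{\max X_n}n\ge-\lambda(L)-\frac CT.\qquad∎$$

## 6. Proof of Theorem 1

We return to the original coordinates. By Fatou's lemma, Theorem 3 bounds any limit in probability of $\max X_n/n$. It therefore suffices to verify (U) for each model, and (L1)–(L2) for the model or for a chain that it dominates. Continuous-time models are observed at integer times.

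### 6.1 Three observations

**(O1)** Suppose that $X'\subset\widetilde X$ and $\mathbb EX'([z,z+1])\le CN$ for all $X$ and $z$. Then (U) holds. Indeed, bound the contribution of $[z,\infty)$ by that of $\widetilde X$. The rest has mean at most $CNf(z)\sum_{j\ge0}e^{-\theta j}$.

**(O2)** Let $s\in\{0,r\}$, and let $\mathcal B_t$ be the free process started from $X$. Minkowski's inequality gives $\mathbb E\langle\mathcal B_t,e_s\rangle^2\le C\langle X,e_s\rangle^2$ for $t\le1$. So the estimate in (L1) holds in either of two situations:

- In discrete time, given $\widetilde X$, the expected removed $e_{2s}$-weight is at most $CN^{-1}\langle\widetilde X,e_s\rangle^2$.
- In continuous time, $e_{2s}$-weight is removed at expected rate at most $CN^{-1}\langle X_t,e_s\rangle^2$.

In the second case, we use that the free descendants at time 1 of a particle removed at $x$ have expected weight at most $Ce^{2sx}$.

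**(O3)** If $X=\{x_1\ge x_2\ge\cdots\}$ and $s\ge0$, then $\sum_i i\,e^{2sx_i}\le\langle X,e_s\rangle^2$.

For (a)–(d), we use the rank order: $Y\preceq X$ if $Y([x,\infty))\le X([x,\infty))$ for all $x$.

### 6.2 Models (a) and (b)

There are at most $N$ particles, so (O1) gives (U).

In (a), only children of rank $i>N$ are removed. By (O3), their weight is at most $N^{-1}\langle\widetilde X,e_s\rangle^2$. In (b), removals occur only when there are $N$ particles. Weight is then removed at rate $Ne^{2sx_N}\le N^{-1}\langle X_t,e_s\rangle^2$. So (O2) gives (L1) in both cases.

For (L2), match particles by rank and give matched particles the same displacements and offspring. Keeping the $N$ rightmost preserves the order. Rematch after each selection.

### 6.3 Model (d)

The largest entry of a product of $n$ i.i.d. matrices has the same law if each factor is transposed. This holds for both ordinary and max products. When $V(0)=\mathbf 1$, the largest entry is within a factor $N$ of $\max_iV_i(n)$. So we may study the transposed model.

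In that model, each particle has $d$ children, and each child is sent to an independent uniform site. Values arriving at the same site are added, or their maximum is taken. Sites with value 0 carry no particle.

In the max version, the child of rank $i$ is removed with conditional probability at most $(i-1)/N$. So (O1)–(O3) give (U) and (L1). Matching parents by rank, with common weights and sites, gives (L2).

The sum version dominates the max version, so it only needs (U). Take $p=1>\theta$. For $f$ as in (U), the ratio $f(\log V)/V$ is nonincreasing in $V$. Hence

$$f(\log(V+V'))\le f(\log V)+f(\log V'), \tag{15}$$

with the convention $f(-\infty)=0$. It follows that

$$\mathbb E\langle X',f\rangle\le\langle X,Pf\rangle\le\langle X,P(f1_{[z,\infty)})\rangle+N\,\mathbb E|\Xi|\,f(z). \tag{16}$$

### 6.4 Model (c)

In the free process, a particle at $x$ splits at rate 1 into $x+\log A$ and $x+\log B$. Let $\mathcal P_t=e^{t\mathcal G}$ be its mean semigroup.

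Take $p=1$ in the sum version and any $p>\theta$ in the max version. By (15), or its obvious analogue for maxima, the drift of $\langle X_t,f\rangle$ is at most $\langle X_t,\mathcal Gf\rangle$. This holds for all positive $f$ with $f/e_p$ nonincreasing and $f/e_\theta$ bounded, a class preserved by $\mathcal P_t$. So $\langle X_t,\mathcal P_{1-t}f\rangle$ is a nonnegative supermartingale on $[0,1]$. This gives (16), and hence (U).

For the lower bound, we define an auxiliary chain. List $x_1\ge\dots\ge x_N$, with $-\infty$ for empty sites. For each pair of ranks $i<j$, perform each of the following moves at rate $1/(N-1)$, and then sort again:

1. Replace $(x_i,x_j)$ by $(x_i+\log A,\ x_i+\log B)$.
2. Replace $x_j$ by $-\infty$.

Both moves preserve the rank order, so (L2) holds. A true collision between ranks $i<j$ produces values at least as large as move 1. So both versions of (c) dominate the auxiliary chain.

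Regard move 2 as a branching of particle $j$ followed by the removal of both children. The particle of rank $i$ then branches at total rate
$$\frac{N-i}{N-1}+\frac{i-1}{N-1}=1,$$
and no two particles branch simultaneously. The auxiliary chain is therefore a subsystem of the free process.

It never becomes empty, because the top particle is never removed. The particle of rank $i$, or its pair of children, is removed at rate $2(i-1)/(N-1)$. So (O2) and (O3) give (L1).

### 6.5 Model (e)

Let $X_t$ be a system of Brownian particles with generator $\partial_x^2$. Each particle splits in two at rate 1. Each pair coalesces at rate $1/N$ with respect to its intersection local time. When $X_0$ is one particle at 0, Shiga's duality [17], also stated in [14, Section 1], says that
$$1-\mathbb Eu(t,x)=\mathbb E\prod_{y\in X_t}\big(1-u(0,x+y)\big).$$
By reflection symmetry,
$$\mathbb P(\max X_t\ge x+x_0)\le\mathbb Eu(t,x)\le\mathbb P(\max X_t\ge x-x_0).$$

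Mueller and Sowers [15] prove that, for large $N$, the speed exists and the width of the region $\{0<u<1\}$ converges in law. Thus $\mathbb Eu(t,ct)$ tends to 1 for $c<v_N$ and to 0 for $c>v_N$. Consequently $\max X_t/t\to v_N$ in probability. We verify the three hypotheses for $X$.

**(L2).** Order configurations by inclusion. At a coalescence, give priority to particles of the smaller system.

**(L1).** Realize $X$ inside branching Brownian motion by removing one particle at each coalescence. Bound the removal rate by summing over all pairs in the free process.

Let $p_t$ be the heat kernel. Pairs descended from two distinct initial particles $x,y$ contribute expected removed weight at most
$$\frac CN\int_0^1\!\!\int e^{2sz}p_t(z-x)p_t(z-y)\,dz\,dt\le\frac CNe^{s(x+y)}.$$
Here we used $p_t(z-x)p_t(z-y)=p_{2t}(x-y)\,p_{t/2}(z-\frac{x+y}2)$.

For pairs with the same initial ancestor, apply this bound at their last common branching point. Their total contribution is at most
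$$\frac CN\int_0^1\mathbb E\langle\mathcal B_t,e_{2s}\rangle\,dt\le\frac CN\langle X,e_{2s}\rangle\le\frac CN\langle X,e_s\rangle^2 .$$
Passing to descendants at time 1 costs a constant factor. This proves (L1).

**(U).** We use a result of Barnes, Mytnik and Sun [1, Theorems 1.2 and 1.4]. Consider local-time coalescing Brownian motions without branching, at a fixed coalescence rate, started from a dense sequence. Their law at positive times does not depend on the sequence, so it is translation invariant. Their mean density is asymptotic to a constant times $1/t$ as $t\downarrow0$.

Every finite configuration extends to a dense sequence. So the mean density from any finite configuration is at most $C/t$ for small $t$. Now rescale space by $N$ and time by $N^2$. With coalescence rate $1/N$ and no branching, the mean number of particles in a unit interval is at most $CN/t$, for $t\le1$ and large $N$.

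Restore branching, fix a finite initial state, and put $\mu(t)=\sup_z\mathbb EX_t([z,z+1])$. This function is bounded on $[0,1]$ by $e|X_0|$.

Colour all particles blue at time $t/2$. When a blue particle splits, colour one child blue and the other red. Children of red particles are red. Blue particles have priority in coalescences.

The blue particles form a pure coalescing system. The red ones can be bounded by ignoring coalescence. For $t\le1$ this gives
$$\mu(t)\le\frac{CN}t+(e^{t/2}-1)\,\mu(t/2)\le\frac{CN}t+t\,\mu(t/2).$$
Iterating from $t=1$ yields
$$\mu(1)\le CN\sum_{j\ge0}2^j\,2^{-j(j-1)/2}\le CN,$$
uniformly in the initial state. So (O1) gives (U). This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Here $\Lambda(s)=a^s+b^s-1$, and $|V|=\sum_iV_i$. The function $s\Lambda'(s)-\Lambda(s)$ is nondecreasing for $s\ge0$. It equals $-1$ at $s=0$ and $a\log a+b\log b-(a+b-1)$ at $s=1$.

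Let $\mathsf M_n$ be the mean matrix of the $n$-th collision, and put $\Pi_{n,m}=\mathsf M_m\cdots\mathsf M_{n+1}$. Let $\nu_n$ be the least $\nu$ for which every entry of $\Pi_{n,n+\nu}$ is positive.

The matrices have positive diagonals, and a fixed finite sequence of collisions produces a positive matrix. So the $\nu_n$ are identically distributed with exponential tails, and $\nu_n=o(n)$ almost surely. In particular, the linear system has growth rate $v_N$ from every nonzero initial state.

**Part 2.** In this case there is a root $\theta\in(0,1)$, so Theorem 1 applies. The root is the unique minimizer of $\Lambda(s)/s$ on $(0,\infty)$, which gives $v<\Lambda(1)$. Also $a^\theta+b^\theta\ge(a+b)^\theta>1$, which gives $v>0$.

**Part 1.** Let $Z_t$ be the total mass of the linear system started from a unit mass at one agent. Then $\log Z_t$ is nonnegative and at most a constant times the number of collisions. So $t^{-1}\mathbb E\log Z_t\to v_N$. Jensen's inequality gives $v_N\le\Lambda(1)$.

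Linearity, symmetry between agents, and concavity of the logarithm give
$$\mathbb E\log Z_{t+s}\ge\mathbb E\log Z_t+\mathbb E\log Z_s.$$
Hence $v_N\ge n^{-1}\mathbb E\log Z_n$ for every $n$. For fixed $n$, the probability that two nonzero agents collide before time $n$ tends to 0 as $N\to\infty$. So $Z_n$ converges in law to $\langle\mathcal B_n,e_1\rangle\ge1$. By Fatou's lemma,
$$\liminf_Nv_N\ge n^{-1}\mathbb E\log\langle\mathcal B_n,e_1\rangle .$$

For $0<s<1$ we have $s\Lambda'(s)<\Lambda(s)$. Biggins' theorem [5, 6] then says that $e^{-n\Lambda(s)}\langle\mathcal B_n,e_s\rangle$ has an almost surely positive finite limit. Convexity of $s\mapsto\log\langle\mathcal B_n,e_s\rangle$, with $s\uparrow1$, gives $\liminf_n n^{-1}\log\langle\mathcal B_n,e_1\rangle\ge\Lambda(1)$. A second use of Fatou's lemma gives $v_N\to\Lambda(1)$.

**The integer-valued system.** In both cases $v_N>0$ for large $N$. Fix such an $N$. Let $V^{(n)}$ be the state after $n$ collisions, and condition on the sequence $\mathcal E$ of colliding pairs.

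The entries of $\Pi_{n,n+\nu_n}$ lie between $C^{-\nu_n}$ and $C^{\nu_n}$. So, for $m\ge n+\nu_n$, the coordinates of $\mathbf 1^{\mathsf T}\Pi_{n,m}$ differ by a factor at most $\Theta_n=C^{2\nu_n}=e^{o(n)}$.

For fixed $n$, the vectors $\mathbf 1^{\mathsf T}\Pi_{n,m}/|\mathbf 1^{\mathsf T}\Pi_{0,m}|$ are bounded in $m$, because $\Pi_{0,n}$ has a positive diagonal. A diagonal subsequence gives positive row vectors $u_n$ with
$$u_{n-1}=u_n\mathsf M_n,\qquad\max u_n\le\Theta_n\min u_n .$$
Given $\mathcal E$, the sequence $W_n=u_nV^{(n)}$ is a nonnegative martingale.

Put $m_n=|\Pi_{0,n}V^{(0)}|=\mathbb E[\,|V^{(n)}|\mid\mathcal E]$. This is nondecreasing because $a+b>1$. Since $W_0=u_n\Pi_{0,n}V^{(0)}$,

$$\Theta_n^{-1}\frac{W_0}{m_n}\le\min u_n\le\max u_n\le\Theta_n\frac{W_0}{m_n}. \tag{17}$$

The finite variances of $\alpha$ and $\beta$ give
$$\mathbb E[(W_n-W_{n-1})^2\mid\mathcal E]\le C(\max u_n)^2m_{n-1}\le C\,W_0^2\,\frac{\Theta_n^2}{m_n}.$$

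Let $\underline m_n$ be the smallest column sum of $\Pi_{0,n}$. It grows exponentially because $v_N>0$, and $m_n\ge|V^{(0)}|\,\underline m_n$. Hence $\Sigma=C\sum_n\Theta_n^2/\underline m_n$ is almost surely finite and does not depend on $V^{(0)}$. Chebyshev's inequality gives
$$\mathbb P(W_\infty=0\mid\mathcal E)\le\Sigma/|V^{(0)}|.$$

On $\{W_\infty>0\}$, (17) gives $\log|V^{(n)}|=\log m_n+o(n)$. The number of collisions grows linearly in time, so the growth rate is $v_N$ on this event. Thus the growth rate is $v_N$ with probability at least $1-\mathbb E\min(1,\Sigma/|V^{(0)}|)$, which tends to 1 as $|V^{(0)}|\to\infty$. By the strong Markov property, the growth rate is $v_N$ almost surely on $\{\sup_t|V(t)|=\infty\}$.

Finally, $a+b>1$ implies $\mathbb P(\alpha+\beta\ge2)>0$. So, for each $M$, from any of the finitely many states with $0<|V|\le M$, the total exceeds $M$ within unit time with positive probability. It follows that the population almost surely either dies out or is unbounded, and that it is unbounded with positive probability. ∎
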